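\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsfonts,mathrsfs}
\usepackage{geometry}
\DeclareMathOperator{\rt}{rt}
\DeclareMathOperator{\lspan}{span}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\out}{out}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{openproblem}{Open Problem}

\begin{document}
\title[Halving the Pin--Frankl bound]{Halving the Pin--Frankl bound on\\the length of the shortest reset words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every synchronizing automaton with $n$ states has a reset word of length at most $n^3/12+o(n^3)$.
The classical bound of Pin and Frankl has the leading coefficient $1/6$.
Szyku{\l}a lowered it to about $0.1664$ in 2017, and Shitov to about $0.1654$ in 2019, which has been the record since then.

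The proof studies the graph of the pairs of states that can be merged within a given time.
It shows that, in a strongly connected automaton, subsets can be compressed much faster than the Pin--Frankl theorem guarantees.
We also obtain a subquadratic bound on the triple rendezvous time.
A reset word within the new bound can be found in polynomial time.
\end{abstract}
\maketitle

\section{Introduction}

Let $\mathscr{A}=(Q,\Sigma,\delta)$ be a complete deterministic finite automaton with a set $Q$ of $n$ \emph{states}, a finite \emph{alphabet} $\Sigma$, and a \emph{transition function} $\delta$.
The state reached from $q$ by reading a word $w\in\Sigma^*$ is denoted by $q\cdot w$.
A subset $S\subseteq Q$ has the image $S\cdot w=\{q\cdot w\mid q\in S\}$ and the preimage $S\cdot w^{-1}=\{q\in Q\mid q\cdot w\in S\}$.
The words with at most $i$ letters form the set $\Sigma^{\le i}$.

The number $|Q\cdot w|$ is the \emph{rank} of $w$, and the words of rank $1$ are \emph{reset words}.
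If there is one, then $\mathscr{A}$ is \emph{synchronizing}, and the least length of such a word is its \emph{reset threshold} $\rt(\mathscr{A})$.
The automaton is \emph{strongly connected} if every state can be mapped to every other state; a word from $\Sigma^{\le n-1}$ is then enough for this.

For two states, let $d(p,q)$ be the least length of a word $w$ with $p\cdot w=q\cdot w$.
We will constantly use the inequality
\begin{equation}\label{eq:drop}
d(p\cdot w,q\cdot w)\ge d(p,q)-|w|.
\end{equation}
For a subset $S$, let $d(S)$ be the minimum of $d(p,q)$ over distinct $p,q\in S$, with $d(S)=\infty$ if $|S|\le1$.
This is the least length of a word that \emph{compresses} $S$, that is, satisfies $|S\cdot w|<|S|$.

\v{C}ern\'{y} \cite{Cerny} constructed automata with reset threshold $(n-1)^2$, and the conjecture named after him asserts that no synchronizing automaton needs more.
The known general upper bounds are far from this value.
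The first cubic one is due to Starke \cite{Starke}.
The classical bound $(n^3-n)/6$ comes from summing the following estimate over all sizes of a subset.

\begin{theorem}[\cite{Frankl,Pin}]\label{thm:pf}
In a synchronizing $n$-state automaton, every subset $S$ with $|S|\ge2$ satisfies
$$d(S)\le\binom{n-|S|+2}{2}.$$
\end{theorem}

Trahtman \cite{Trahtman} proposed to reach the coefficient $7/48$ by means of words that \emph{avoid} a state, that is, leave it outside the image, but a key lemma of his proof is false \cite{GJT}.
Szyku{\l}a \cite{Szykula} showed that a word of linear length either avoids a given state or compresses the current subset, and deduced a bound with the coefficient about $0.1664$.
Shitov \cite{Shitov} refined this method and obtained about $0.1654$.
The recent papers \cite{RV,SzykulaOpen} list this as the best known general bound.

Much more is known for restricted classes, such as Eulerian automata \cite{Kari} and one-cluster automata \cite{Zhu}; a catalogue is kept in \cite{Volkov}.
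Rodaro and Venturi \cite{RV} recently proved the bound $n(n-1)^2/12$ for strongly connected simple automata without words of rank $2$.
Their method is algebraic, and we do not use it.

Our contribution is a better bound on $d(S)$ in the strongly connected case.
Roughly speaking, we attach to the automaton a number $\kappa\in[0,1/2]$, determined by the ranks of short words, and prove two facts.
A subset with noticeably more than $\kappa n$ states is compressed by a word of length $o(n^2)$.
A subset with $sn$ states, where $s\le\kappa$, is compressed by a word of length $(1/2-\min\{\kappa,2s\})n^2+o(n^2)$.
After summation, the worst case is $\kappa=1/3$.
This gives, for all synchronizing automata and independently of the alphabet,
$$\rt(\mathscr{A})\le\frac{n^3}{12}+o(n^3).$$
The improvement is asymptotic: our proof provides no explicit estimate of the error term.

The graph of the pairs with $d(p,q)$ below a threshold was studied by Gonze and Jungers \cite{GJ}.
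The closest earlier argument is that of Behague and Johnson \cite{BJ}, who bounded the time needed to merge a few states by moving one state around with words of large rank and counting pairs.
Section~2 develops this idea and shows that, on suitable images, the graph looks the same from every state.
Section~3 deals with large subsets, Section~4 proves the bound, and Section~5 lists some questions.
The tools borrowed from other areas are credited where they appear.

\section{Stable images}

We need a single fact from linear algebra.
It is the ascending chain argument, in essentially the form in which it occurs in \cite[Lemmas~2 and~13]{Szykula}.

\begin{lemma}\label{lem:linear}
Let $\mathscr{A}$ be synchronizing, and let $Y,P\subseteq Q$ with $|Y|\ge2$.
Then $|Y\cap P\cdot w^{-1}|\ne1$ for some $w\in\Sigma^{\le n-1}$.
\end{lemma}
\begin{proof}
Let $x_w\in\mathbb{R}^Q$ be the vector with $x_w(p)=|\{q\in Y\mid q\cdot w=p\}|$, and let $L_i=\lspan\{x_w\mid w\in\Sigma^{\le i}\}$.
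Every letter $a$ induces a linear map taking $x_w$ to $x_{wa}$, so the chain $L_0\subseteq L_1\subseteq\cdots$ is constant from its first equality on.
As $\dim L_0=1$, the space $L_{n-1}$ contains all the vectors $x_w$.

If the lemma fails, then the linear equation $|Y|\sum_{p\in P}x(p)=\sum_{p\in Q}x(p)$ holds on $L_{n-1}$.
Hence $|Y\cap P\cdot w^{-1}|=1$ for every word $w$.
For a reset word, however, this number is $0$ or $|Y|$.
\end{proof}

To avoid long hierarchies of small parameters, we pass to a limit.
We fix a sequence of strongly connected synchronizing automata whose numbers of states tend to infinity, together with a non-principal ultrafilter on its indices.
A state, a subset, a word, a function, or a length now means a sequence of such objects, one for each automaton, and the index is omitted.
A \emph{constant} is a number that does not depend on the index.

A condition is \emph{finitary} if it can be checked in a single automaton, like $A\cap B=\emptyset$ or $|w|\le n^2/5$.
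We say that it holds if the set of indices at which it is true belongs to the ultrafilter; thus either it or its negation holds.
Limits are taken along the ultrafilter, so every bounded sequence has one.
We write $x=o(y)$ if $\lim x/y=0$, and $x=O(y)$ if $|x|\le Cy$ for a constant $C$.
Two standard principles will be used.
\begin{itemize}
\item \emph{Uniformity.}
Suppose that a finite set of objects is given in each automaton, and that an estimate with an $o(\cdot)$ error holds for every choice from these sets.
Then it holds uniformly, because we can choose the worst object at each index.
So such estimates may be summed and averaged.
\item \emph{Diagonalization.}
Let $P_1,P_2,\ldots$ be finitary conditions.
If for each constant $j$ some object satisfies $P_1,\ldots,P_j$, then some object satisfies all of them.
Indeed, in the $k$-th automaton we choose an object satisfying $P_1,\ldots,P_j$ with $j\le k$ as large as possible.
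\end{itemize}
Note that $x=o(y)$ is the list of the conditions $|x|\le y/j$.
Also, if a non-empty family is defined by a list of finitary conditions, then the limit of a bounded quantity $x$ attains its infimum $c$ on this family: we add the conditions $x\le c+1/j$ and diagonalize.
The same holds for the supremum.

The \emph{measure} of a subset is $\mu(A)=\lim|A|/n$.
Sets of measure $0$ are \emph{null}, and $A\approx B$ means that the symmetric difference $A\triangle B$ is null.
A null set need not be empty, and this distinction will matter.
A word is \emph{short} if its length is $o(n^2)$.
For a constant $t>0$ we put
$$N_t(p)=\{q\in Q\mid d(p,q)\le tn^2\}.$$

Let $u$ be a short word and let $R=Q\cdot u$.
As in the induced automata of \cite{BS}, the words of the form $wu$ act on $R$.
A \emph{move} of $R$ is a short word $z$ such that $R\cdot z\subseteq R$ and $R\cdot z\approx R$.
The image $R$ is \emph{stable} if $\mu(R)>0$ and $wu$ is a move for every $w\in\Sigma^{\le n-1}$.

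Outside a null set, a move agrees with a permutation of $R$.
Therefore, on subsets of $R$, it preserves the measure and commutes with Boolean operations up to null sets.
The empty word is a move, and so is the concatenation of two moves.
If $R$ is stable, then every $p\in R$ can be mapped to every $q\in R$ by a move: we map $p$ into $\{q\}\cdot u^{-1}$ and apply $u$.

We will compare two scales of lengths. Let
$$r_1=\inf\{\mu(Q\cdot v)\mid |v|=O(n)\},\qquad r_2=\inf\{\mu(Q\cdot v)\mid v\text{ is short}\},\qquad\kappa=\min\{r_1/2,\,r_2\}.$$

\begin{lemma}\label{lem:images}
There are short words $u_1,u_2$ whose images $R_i=Q\cdot u_i$ satisfy $R_2\subseteq R_1$ and $\mu(R_i)=r_i$, and such that:
\begin{enumerate}
\item $wu_1$ is a move of $R_1$ for every $w\in\Sigma^{\le n-1}$;
\item $wu_2$ is a move of $R_2$ for every short word $w$.
\end{enumerate}
In particular, both images are stable if $r_2>0$.
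\end{lemma}
\begin{proof}
Let $P_j$ be the condition that $|u|\le n^2/j$, that $|Q\cdot u|\le(r_1+1/j)n$, and that $|Q\cdot uwu|\ge(r_1-1/j)n$ for all $w\in\Sigma^{\le n-1}$.
A word $u$ of length $O(n)$ with $\mu(Q\cdot u)<r_1+1/j$ satisfies $P_1,\ldots,P_j$, since $uwu$ also has length $O(n)$.
Diagonalization gives $u_1$.

Let $u$ be a short word attaining the infimum $r_2$, and put $u_2=uu_1$.
Then $R_2\subseteq R_1$, and the remaining claims follow from the minimality of $r_2$.
\end{proof}

We fix these words and images from now on.
The next lemma says that, on a stable image, the graph given by $N_t$ is almost regular and the moves are almost automorphisms.
It is important that this holds at every single state.

\begin{lemma}\label{lem:regular}
Let $R$ be stable.
For all constants $t>0$ outside a countable set, there is a constant $\rho=\rho_R(t)$ such that for every $p\in R$ and every move $z$:
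\begin{enumerate}
\item $\mu(N_t(p)\cap R)=\rho\,\mu(R)$;
\item $(N_t(p)\cap R)\cdot z\approx N_t(p\cdot z)\cap R$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $g(t)=\sup_{p\in R}\mu(N_t(p)\cap R)$ is non-decreasing, so it is continuous outside a countable set.
For constants $t<t'$, inequality \eqref{eq:drop} gives
\begin{equation}\label{eq:inclusion}
N_t(p\cdot z)\cap R\cdot z\subseteq(N_{t'}(p)\cap R)\cdot z.
\end{equation}
Since $R\cdot z\approx R$ and $p\cdot z$ can be any state of $R$, we get $g(t)\le\mu(N_{t'}(p)\cap R)\le g(t')$ for every $p\in R$.
Hence (1) holds, with $\rho=g(t)/\mu(R)$, at every point of continuity of $g$.

At such a point $t$, both sets in (2) have measure $g(t)$.
By \eqref{eq:inclusion}, up to null sets they lie in $(N_{t'}(p)\cap R)\cdot z$, whose measure is at most $g(t')$.
Letting $t'$ decrease to $t$ proves (2).
\end{proof}

We call such values of $t$ \emph{admissible} for $R$.

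A \emph{weight} on $R$ is a function $\omega\colon R\to[0,1]$.
It defines $\mu_\omega(A)=\lim\frac1n\sum_{p\in A\cap R}\omega(p)$.
The weight is \emph{$\varepsilon$-invariant} if
$$\lim\frac1n\sum_{p\in R}|\omega(p\cdot z)-\omega(p)|\le\varepsilon\quad\text{for every move $z$},$$
and \emph{invariant} if this holds with $\varepsilon=0$.
An $\varepsilon$-invariant weight satisfies $|\mu_\omega(A\cdot z)-\mu_\omega(A)|\le\varepsilon$ for all $A\subseteq R$.

\begin{lemma}\label{lem:weights}
Let $R$ be stable, $t$ admissible, $\rho=\rho_R(t)$, and $\omega$ an $\varepsilon$-invariant weight.
Then $|\mu_\omega(N_t(p))-\rho\,\mu_\omega(R)|\le\varepsilon$ for every $p\in R$.
\end{lemma}
\begin{proof}
Every $q\in R$ is the image of $p$ under a move, so Lemma~\ref{lem:regular}(2) gives $|\mu_\omega(N_t(p))-\mu_\omega(N_t(q))|\le\varepsilon$.
We average this over $q$.
By the symmetry of $d$ and Lemma~\ref{lem:regular}(1),
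$$\lim\frac1{n|R|}\sum_{q\in R}\ \sum_{x\in N_t(q)\cap R}\omega(x)=\lim\frac1n\sum_{x\in R}\omega(x)\frac{|N_t(x)\cap R|}{|R|}=\rho\,\mu_\omega(R).\qedhere$$
\end{proof}

Synchronization prevents the moves from permuting a bounded number of blocks.

\begin{lemma}\label{lem:blocks}
Let $R=Q\cdot u$ be stable, $\omega$ an invariant weight, and $A\subseteq R$ a subset with $\mu_\omega(A)>0$.
Suppose that for all moves $z,z'$, the set $A\cdot z\cap A\cdot z'$ is empty or satisfies $\mu_\omega(A\cdot z\cap A\cdot z')>\mu_\omega(A)/2$.
Then this set is never empty.
\end{lemma}
\begin{proof}
Write $z\sim z'$ if $A\cdot z\cap A\cdot z'\ne\emptyset$.
Two subsets of $A\cdot z'$ that each carry more than half of its weight must intersect, so $\sim$ is an equivalence relation.
Inequivalent moves give disjoint sets of weight $\mu_\omega(A)$, so the number $k$ of classes is a finite constant.
Suppose that $k\ge2$, and let $z_1,\ldots,z_k$ represent the classes.

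For a move $y$ and $i\ne j$, the set $A\cdot z_iy\cap A\cdot z_jy$ is null, and therefore empty by the assumption.
So $z_1y,\ldots,z_ky$ again represent all the classes.

In each automaton, let $K$ be the union of those sets $A\cdot z_iwu$, with $1\le i\le k$ and $w\in\Sigma^{\le n-1}$, that intersect $A\cdot z_1$.
Fix $p\in A$.
By the transitivity of $\sim$, for $w\in\Sigma^{\le n-1}$ we have $p\cdot z_iwu\in K$ if and only if $z_iwu\sim z_1$.
This happens for exactly one $i$.
Thus the sets $Y=\{p\cdot z_1,\ldots,p\cdot z_k\}$ and $P=K\cdot u^{-1}$ contradict Lemma~\ref{lem:linear}.
\end{proof}

A vertex of an independent set is non-adjacent to all of this set.
We now show that in our graphs it has twice as many non-neighbours, as long as there is room for them.
This is an analogue of Kemperman's inequality for connected compact groups \cite{Kemperman}.
The proof adapts his intersection and union transform; compare also the method of atoms \cite{Hamidoune}.

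\begin{lemma}\label{lem:kemperman}
Let $R$ be stable, $t$ admissible, $\rho=\rho_R(t)$, and $\omega$ an invariant weight with $\mu_\omega(R)>0$.
Let $A_0\subseteq R$ be a non-empty subset such that $N_t(p)\cap A_0$ is null for every $p\in A_0$.
Then
$$1-\rho\ge\min\left\{1,\ \frac{2\mu_\omega(A_0)}{\mu_\omega(R)}\right\}.$$
\end{lemma}
\begin{proof}
Call a pair $(A,B)$ of non-empty subsets of $R$ \emph{separated} if $N_t(p)\cap B$ is null for every $p\in A$, and $N_t(q)\cap A$ is null for every $q\in B$.
The pair $(A_0,A_0)$ is separated.
By Lemma~\ref{lem:regular}(2), moves map separated pairs to separated pairs.
If $(A,B)$ and $(A',B')$ are separated, then so is each of the pairs $(A\cap A',B\cup B')$ and $(A\cup A',B\cap B')$, provided that the intersection in it is non-empty.

By uniformity, being separated is a list of finitary conditions.
So we can choose a separated pair $(A,B)$ with the largest sum $\sigma=\mu_\omega(A)+\mu_\omega(B)$ and, subject to this, with the smallest $\mu_\omega(A)$.
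Then $\sigma\ge2\mu_\omega(A_0)$ and $\mu_\omega(A)\le\mu_\omega(B)$.

If $\mu_\omega(A)=0$, take any $p\in A$.
Lemma~\ref{lem:weights} gives $\rho\,\mu_\omega(R)=\mu_\omega(N_t(p))\le\mu_\omega(R)-\sigma$, and we are done.

Suppose that $\mu_\omega(A)>0$.
Let $z,z'$ be moves with $A\cdot z\cap A\cdot z'\ne\emptyset$.
We claim that the separated pair $(A\cdot z\cap A\cdot z',\,B\cdot z\cup B\cdot z')$ has sum at least $\sigma$.
If $B\cdot z$ and $B\cdot z'$ are disjoint, then their union has weight $2\mu_\omega(B)\ge\sigma$.
Otherwise $(A\cdot z\cup A\cdot z',\,B\cdot z\cap B\cdot z')$ is also separated and has sum at most $\sigma$, while the two sums add up to $2\sigma$.
This proves the claim, and the choice of $A$ now forces $\mu_\omega(A\cdot z\cap A\cdot z')=\mu_\omega(A)$.

By Lemma~\ref{lem:blocks}, this equality holds for all moves $z,z'$.
In particular, $\mu_\omega(A\triangle A\cdot z)=0$ for every move $z$.
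Hence the weight $\omega'$ that equals $\omega$ on $A$ and $0$ elsewhere is invariant.
For $q\in B$, Lemma~\ref{lem:weights} gives $\rho\,\mu_\omega(A)=\mu_{\omega'}(N_t(q))=0$.
So $\rho=0$.
\end{proof}

Another factor of up to $2$ is gained when we pass from $R_2$ to $R_1$.

\begin{lemma}\label{lem:lift}
Suppose that $r_2>0$, let $t$ be admissible for $R_1$ and $R_2$, and put $\rho_i=\rho_{R_i}(t)$.
Then
$$r_1(1-\rho_1)\ge2\kappa(1-\rho_2).$$
\end{lemma}
\begin{proof}
Consider the non-empty sets of the form
$$A=R_2\cdot z_1\cap\dots\cap R_2\cdot z_k,$$
where $k\ge1$ is a constant and $z_1,\ldots,z_k$ are moves of $R_1$.
Let $\beta$ be the infimum of their measures.
For a constant $\varepsilon>0$, choose such a set $A$ with $\mu(A)<\beta+\varepsilon$.

Suppose first that $\beta=0$.
Take $p\in A$, write $p=p_i\cdot z_i$ with $p_i\in R_2$, and put
$$Y_i=(R_2\cdot z_i)\setminus N_t(p),\qquad Y=R_2\setminus N_t(p\cdot u_2).$$
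Lemma~\ref{lem:regular}(2) for the move $z_i$ of $R_1$ gives $Y_i\approx(R_2\setminus N_t(p_i))\cdot z_i$.
The same lemma for the move $z_iu_2$ of $R_2$ then gives $Y_i\cdot u_2\approx Y$.
So, outside a null set, every $y\in Y$ has a preimage under $u_2$ in each of $Y_1,\ldots,Y_k$.
If these preimages coincide, then $y\in A\cdot u_2$, and this set has measure less than $\varepsilon$.
Otherwise $y$ has two distinct preimages in $R_1\setminus N_t(p)$.
Therefore
$$r_1(1-\rho_1)\ge2(\mu(Y)-\varepsilon)=2r_2(1-\rho_2)-2\varepsilon.$$
As $\varepsilon$ is arbitrary and $r_2\ge\kappa$, the claim follows.

Suppose now that $\beta>0$, and take $\varepsilon<\beta$.
For a move $z$ of $R_1$, the set $A\cdot z$ is contained in $\bigcap_iR_2\cdot z_iz$ and differs from it by a null set.
So whenever $A\cdot z\cap A\cdot z'$ is non-empty, its measure is at least $\beta>\mu(A)/2$.
By Lemma~\ref{lem:blocks} with the weight $1$, it is always non-empty.
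Hence $\mu(A\triangle A\cdot z)\le2\varepsilon$ for every move $z$, and the indicator function of $A$ is a $2\varepsilon$-invariant weight on $R_1$.

Put $X=R_2\cdot z_1$, so that $A\subseteq X\subseteq R_1$.
Every $p\in X$ satisfies $\mu(N_t(p)\cap A)\ge\rho_1\mu(A)-2\varepsilon$ by Lemma~\ref{lem:weights}.
Every $q\in A$ has the form $q'\cdot z_1$ with $q'\in R_2$, so Lemma~\ref{lem:regular} gives $\mu(N_t(q)\cap X)=\mu(N_t(q')\cap R_2)=\rho_2r_2$.
Counting the pairs $(p,q)\in X\times A$ with $q\in N_t(p)$ in two ways, we obtain
$$r_2(\rho_1\mu(A)-2\varepsilon)\le\mu(A)\rho_2r_2.$$
Thus $\rho_1\le\rho_2+2\varepsilon/\beta$ for every small $\varepsilon$, so $\rho_1\le\rho_2$.
Since $r_1\ge2\kappa$, the claim follows again.
\end{proof}

\section{Compressing large subsets}

In this section we show that every subset of measure greater than $\kappa$ is compressed by a short word.
The hard case is when $R_2$ contains few pairs with a small value of $d$.
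For it we need a fact about ordinary finite graphs, which is the usual argument behind the induced matching theorem of Ruzsa and Szemer\'{e}di \cite{RS}.

\begin{lemma}\label{lem:cleaning}
For every $\gamma>0$ there is $\eta>0$ such that every graph on $n$ vertices, with $n$ large enough, has a set $E_0$ of at most $\gamma n^2$ edges with the following property.
If a vertex set $X$ spans at most $\eta n^2$ edges, then some set of at most $\gamma n$ vertices meets all the edges spanned by $X$ that are not in $E_0$.
\end{lemma}
\begin{proof}
We may assume that $\gamma<1$. Put $\xi=\gamma/4$.
Szemer\'{e}di's regularity lemma \cite{Szemeredi} gives a number $M=M(\xi)$ and a partition of the vertices into $V_0,\ldots,V_k$ such that $1/\xi\le k\le M$, $|V_0|\le\xi n$, the other parts have a common size $L$, and all but at most $\xi k^2$ pairs of these parts are $\xi$-regular.
Here a pair is $\xi$-regular if its edge density changes by at most $\xi$ when both parts are replaced with subsets of size at least $\xi L$.

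Let $E_0$ consist of the edges that meet $V_0$, lie inside a part, or belong to a pair that is not $\xi$-regular or has density below $2\xi$.
There are at most $\xi n^2$ edges of each of these four kinds.

Given $X$, let $Z$ be the union of those sets $X\cap V_i$, $i\ge1$, that have fewer than $\xi L$ elements.
Then $|Z|\le\xi n$.
If an edge outside $E_0$ lies in $X\setminus Z$, then the regularity of its pair shows that $X$ spans at least $\xi^3L^2\ge\xi^3n^2/(4M^2)$ edges.
So we can take $\eta=\xi^3/(5M^2)$.
\end{proof}

The next two statements share the following setting.
Let $v$ be a word of length $O(n)$ whose image $V=Q\cdot v$ has at least two states.
Let $t>0$ be a constant, let $S\subseteq V$ be a non-empty subset with $d(S)>tn^2$, and put
$$S^+=(V\setminus S)\cap\bigcup_{p\in S}N_t(p).$$

We will show that $S^+$ cannot be much smaller than $S$.
The idea is to keep tokens on some states, with heights that record how far they are from being merged.
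If $S^+$ is small, then after avoiding a suitable state we can increase the heights in total.
The exchange used for this is a weighted form of classical arguments on maximum independent sets \cite{Hajnal,NT}.
Avoiding takes $O(n)$ letters, and by Lemma~\ref{lem:cleaning} each letter lowers only a few tokens.
So the heights could be increased forever, which is impossible.

\begin{lemma}\label{lem:sparse}
Suppose that there is a short word $u$ whose image $R=Q\cdot u$ contains only $o(n^2)$ pairs with $d(p,q)\le tn^2$.
Then $|S^+|\ge(1-o(1))|S|$.
\end{lemma}
\begin{proof}
Suppose for a contradiction that $|S^+|\le(1-3\varepsilon)|S|$ for a constant $0<\varepsilon<1/3$.
Fix a constant $C$ with $n+|v|\le Cn$, and put
$$\gamma=\frac{\varepsilon^2t}{100C},\qquad m=\left\lfloor\frac{tn^2}{10}\right\rfloor.$$
Let $G$ be the graph on $Q$ whose edges are the pairs of distinct states with $d(p,q)\le tn^2/2$, and let $E_0$ be the set from Lemma~\ref{lem:cleaning} for $G$ and $\gamma$.
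Let $\Lambda$ be the set of the integers in $(tn^2/4,\,tn^2/2]$ that are not the value of $d$ on any edge from $E_0$.
Then $|\Lambda|\ge tn^2/4-1-\gamma n^2\ge2m$.

If $w$ is short, then by \eqref{eq:drop} and the assumption, $R\cdot w$ spans $o(n^2)$ edges of $G$. Hence:
\begin{itemize}
\item[$(*)$] For every short word $w$, some set of at most $\gamma n$ states meets all the pairs $\{p,q\}\subseteq R\cdot w$ with $d(p,q)\in\Lambda$.
\end{itemize}

\smallskip\noindent\emph{Height functions.}
Let $D(p,q)$ be the number of elements of $\Lambda$ not exceeding $d(p,q)$.
A \emph{height function} is a map $F\colon Q\to\{0,\ldots,m\}$ such that
$$F(p)+F(q)\le D(p,q)\quad\text{for all distinct }p,q\in\supp F,$$
where $\supp F=\{p\mid F(p)>0\}$.
This implies $d(\supp F)>tn^2/4$, so words of length $O(n)$ are injective on the support.

Let $a$ be a letter, and let $Z\subseteq\supp F$ meet all the pairs in the support with $d(p,q)\in\Lambda$.
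A \emph{step} with $a$ and $Z$ produces the function $F'$ with $F'(p\cdot a)=F(p)-1$ for $p\in Z$, with $F'(p\cdot a)=F(p)$ for the other $p\in\supp F$, and with value $0$ elsewhere.
By \eqref{eq:drop}, applying $a$ lowers $D(p,q)$ by at most $1$, and only if $d(p,q)\in\Lambda$.
So $F'$ is a height function.

For a word $w$ and a height function $F$, define
$$\out(w,F)=\sum_{p\notin R\cdot w}F(p)^2,\qquad\Psi(w,F)=\sum_{p\in Q}F(p)^2-\varepsilon\out(w,F)-\gamma nm|w|.$$
Since $a$ maps $R\cdot w$ into $R\cdot wa$, a step satisfies
\begin{equation}\label{eq:step}
\out(wa,F')\le\out(w,F),\qquad\Psi(wa,F')\ge\Psi(w,F)-2\sum_{p\in Z}F(p)-\gamma nm.
\end{equation}

In each automaton, the pairs $(w,F)$ with $\Psi(w,F)\ge0$ form a finite non-empty set.
Fix a pair $(w,F)$ that maximizes $\Psi$.
Starting from $F$, perform the steps with the consecutive letters of $u$, always taking the whole support as $Z$.
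The resulting height function is supported in $R$, so together with the empty word it gives a value of $\Psi$ of at least $\sum_pF(p)^2-2nm|u|$.
By maximality, $\varepsilon\out(w,F)+\gamma nm|w|\le2nm|u|$.
As $|u|=o(m)$, we conclude that
\begin{equation}\label{eq:max}
w\text{ is short}\qquad\text{and}\qquad\out(w,F)=o(nm^2).
\end{equation}

\smallskip\noindent\emph{The state to be avoided.}
A \emph{cell} is a pair $(p,i)\in V\times\{1,\ldots,m\}$, and its \emph{mass} is $2i-1$.
Two cells $(p,i)$ and $(q,j)$ \emph{conflict} if $p\ne q$ and $i+j>D(p,q)$.
For a set $A$ of cells, let $\|A\|$ be its total mass, and let $\partial A$ be the set of the cells that conflict with a cell of $A$.

Put $\widehat S=S\times\{1,\ldots,m\}$.
A conflict implies $D(p,q)<2m\le|\Lambda|$, and so $d(p,q)<tn^2/2$.
Thus $\widehat S$ is conflict-free and $\partial\widehat S\subseteq S^+\times\{1,\ldots,m\}$.
Choose $A\subseteq\widehat S$ that maximizes
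$$(1-2\varepsilon)\|A\|-\|\partial A\|.$$
For $\widehat S$ itself this expression is at least $(1-2\varepsilon)|S|m^2-|S^+|m^2\ge\varepsilon|S|m^2$.
Hence $\|A\|\ge\varepsilon|S|m^2$, and there is a state $q_0\in S$ whose cells in $A$ have total mass at least $\varepsilon m^2$.

If $I$ is a conflict-free set of cells, then $\partial(A\cap I)\subseteq\partial A\setminus I$.
Comparing $A$ with $A\cap I$, we therefore get
\begin{equation}\label{eq:exchange}
\|I\cap\partial A\|\le\|\partial A\|-\|\partial(A\cap I)\|\le(1-2\varepsilon)\|A\setminus I\|.
\end{equation}

\smallskip\noindent\emph{Avoiding.}
Let $Y=\supp F$.
There is a word $x\in\Sigma^{\le n-1}$ with $q_0\notin Y\cdot xv$.
For $|Y|\ge2$, this follows from Lemma~\ref{lem:linear} with $P=\{q_0\}\cdot v^{-1}$, because $xv$ is injective on $Y$.
For $|Y|\le1$, it follows from strong connectivity and $|V|\ge2$.

Starting from $(w,F)$, perform the steps with the consecutive letters of $xv$.
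When the current pair is $(w',F')$, let $Z$ consist of the states of $\supp F'$ that lie outside $R\cdot w'$ or in the set given by $(*)$ for $w'$.
By \eqref{eq:step}, \eqref{eq:max}, and the Cauchy--Schwarz inequality,
$$\sum_{p\in Z}F'(p)\le\gamma nm+\sqrt{n\out(w,F)}=(\gamma+o(1))nm.$$
So each of these at most $Cn$ steps lowers $\Psi$ by at most $4\gamma nm$.
We arrive at a height function $F_1$ supported in $V\setminus\{q_0\}$ with
\begin{equation}\label{eq:loss}
\Psi(wxv,F_1)\ge\Psi(w,F)-4\gamma Cn^2m\ge\Psi(w,F)-\varepsilon^2m^2/2.
\end{equation}

\smallskip\noindent\emph{The exchange.}
The set of cells $I=\{(p,i)\mid 1\le i\le F_1(p)\}$ is conflict-free, and hence so is $I'=(I\setminus\partial A)\cup A$.
Let $F_2(p)$ be the largest $i$ with $(p,i)\in I'$, or $0$ if there is none.
Then $F_2$ is a height function.
The cells of $I$ at a state $p$ have total mass $F_1(p)^2$, and those of $I'$ have total mass at most $F_2(p)^2$.
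Every squared height enters $\Psi$ with the coefficient $1$ or $1-\varepsilon$.
So by \eqref{eq:exchange},
$$\Psi(wxv,F_2)-\Psi(wxv,F_1)\ge(1-\varepsilon)\|A\setminus I\|-\|I\cap\partial A\|\ge\varepsilon\|A\setminus I\|\ge\varepsilon^2m^2,$$
where the last inequality holds because $I$ has no cell at $q_0$.
Together with \eqref{eq:loss}, this contradicts the maximality of $\Psi(w,F)$.
\end{proof}

When the assumption of Lemma~\ref{lem:sparse} is not available, the same conclusion follows from Lemma~\ref{lem:regular}.

\begin{theorem}\label{thm:hall}
In the setting above, we always have $|S^+|\ge(1-o(1))|S|$.
\end{theorem}
\begin{proof}
If $r_2=0$, then Lemma~\ref{lem:sparse} applies with $u=u_2$.
Otherwise, take $t'<t$ admissible for $R_2$, and put $\rho=\rho_{R_2}(t')$.
If $\rho=0$, then Lemma~\ref{lem:sparse} applies with $u=u_2$ and with $t'$ in place of $t$, which can only make $S^+$ smaller.

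Suppose that $\rho>0$.
The set $S'=S\cdot u_2$ has $|S|$ states and satisfies $d(S')>t'n^2$.
Let $W=(R_2\setminus S')\cap\bigcup_{p\in S'}N_{t'}(p)$.
Every $p\in R_2$ has $|N_{t'}(p)\cap R_2|=(\rho r_2+o(1))n$, and for $p\in S'$ all of these states except $p$ lie in $W$.
Hence $\mu(W)>0$, and double counting gives $|W|\ge(1-o(1))|S|$.

By the minimality of $r_2$ we have $V\cdot u_2\approx R_2$.
So all but $o(n)=o(|W|)$ states of $W$ have a preimage under $u_2$ in $V$.
These preimages are not in $S$, and by \eqref{eq:drop} they belong to $S^+$.
\end{proof}

\begin{corollary}\label{cor:large}
If a subset $S\subseteq Q$ satisfies $d(S)>tn^2$ for a constant $t>0$, then $\mu(S)\le\kappa$.
\end{corollary}
\begin{proof}
We may assume that $|S|\ge2$.
Short words are injective on $S$, so $\mu(S)\le r_2$.
Let $v$ have length $O(n)$.
Theorem~\ref{thm:hall} for $S\cdot v$ and $t/2$ gives $|Q\cdot v|-|S|\ge(1-o(1))|S|$.
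Taking the infimum over $v$, we get $\mu(S)\le r_1/2$.
\end{proof}

Theorem~\ref{thm:hall} also applies to singletons.
This gives the following corollary, in which $o(n^2)$ has its ordinary meaning.

\begin{corollary}\label{cor:triple}
In a strongly connected synchronizing $n$-state automaton, every state can be merged with some other state by a word of length $o(n^2)$.
In every synchronizing $n$-state automaton, some three distinct states can be merged by a word of length $o(n^2)$.
\end{corollary}
\begin{proof}
If one of the claims fails for strongly connected automata, then for some constant $t>0$ there is a sequence of such automata in which more than $tn^2$ letters are needed.
For the first claim, we apply Theorem~\ref{thm:hall} with $v$ empty and $S$ consisting of the given state.
For the second one, we take as $v$ a letter that maps two states to a state $q$, and $S=\{q\}$; here $|V|\ge2$, as otherwise $v$ already merges three states.
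In both cases $S^+\ne\emptyset$, which is a contradiction.

In an arbitrary synchronizing automaton, the states reachable from every state form a strongly connected synchronizing subautomaton.
If it has at least three states, we merge three of them.
Otherwise, any three states can be mapped into it with at most $3n$ letters and then merged with at most one more letter.
\end{proof}

\section{The new bound on reset threshold}

We return to the fixed sequence of automata and consider subsets of measure at most $\kappa$.
Corollary~\ref{cor:large} lets us apply Lemma~\ref{lem:kemperman} with a weight of total measure at most $\kappa$.
We find this weight by the minimal norm argument known from mean ergodic theorems \cite{AB}.

\begin{lemma}\label{lem:small}
Suppose that $r_2>0$, and let $t$ be admissible for $R_2$.
If $S\subseteq R_2$ satisfies $d(S)>tn^2$ and $\mu(S)=s>0$, then
$$1-\rho_{R_2}(t)\ge\min\{1,\ 2s/\kappa\}.$$
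\end{lemma}
\begin{proof}
Let $P_j$ be the condition on a length $\ell$ that $\ell\le n^2/j$ and that every set $I$ with $d(I)>\ell$ has at most $(\kappa+1/j)n$ states.
By Corollary~\ref{cor:large}, the length $\lfloor n^2/j\rfloor$ satisfies $P_1,\ldots,P_j$.
Let $\ell$ satisfy all these conditions, and let $I$ be a largest subset of $R_2$ with $d(I)>\ell$.
Then $\ell=o(n^2)$ and $\mu(I)\le\kappa$.

\smallskip\noindent\emph{An invariant weight.}
A \emph{random move} is a word $z=wu_2$, where $w$ is drawn from a probability distribution on $\Sigma^{\le L}$ for some $L=o(n^2)$.
It defines the weight $\omega(p)=\Pr[p\cdot z\in I]$ on $R_2$, and by uniformity $\mu_\omega(R_2)=\mu(I)\le\kappa$.
Choose a random move that minimizes $\|\omega\|_2^2=\lim\frac1n\sum_{p\in R_2}\omega(p)^2$.

Let $y$ be a move of $R_2$ and let $\omega'(p)=\omega(p\cdot y)$.
Then $\|\omega'\|_2=\|\omega\|_2$, and $(\omega+\omega')/2$ is the weight of the even mixture of $z$ and $yz$, which is again a random move.
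Hence
$$\|\omega-\omega'\|_2^2=4\|\omega\|_2^2-4\|(\omega+\omega')/2\|_2^2\le0.$$
By the Cauchy--Schwarz inequality, $\omega$ is invariant.

\smallskip\noindent\emph{Copies of $S$.}
Consider a value $z$ of the random move.
It is injective on $S$, and $d(S\cdot z)>\ell$.
For $J\subseteq S\cdot z$, let $I_J$ be the set of the states $x\in I$ with $d(x,q)\le\ell$ for some $q\in J$.
The union $(I\setminus I_J)\cup J$ is disjoint, and its value of $d$ exceeds $\ell$.
So $|I_J|\ge|J|$ by the choice of $I$.
By Hall's marriage theorem, there is an injection $\phi\colon S\to I$ with $d(p\cdot z,\phi(p))\le\ell$ for all $p\in S$.

Since $R_2\cdot z\approx R_2$, for all but $o(n)$ states $p\in S$ we can choose $p'\in R_2$ with $p'\cdot z=\phi(p)$.
Let $S_z$ be the set of these states $p'$.
Then $\mu(S_z)=s$ and $S_z\cdot z\subseteq I$.
We have $d(p,p')\le|z|+\ell=o(n^2)$, so by Lemma~\ref{lem:images}(2) the states $p$ and $p'$ are merged by a move of $R_2$.
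Lemma~\ref{lem:regular}(2) now gives
\begin{equation}\label{eq:twins}
N_t(p)\cap R_2\approx N_t(p')\cap R_2.
\end{equation}
Let $e(X,Y)$ be the number of the pairs $(p,q)\in X\times Y$ with $q\in N_t(p)$.
We have $e(S,S)=|S|$.
Using \eqref{eq:twins} once in each argument, we get, uniformly for all values $z,z'$ of the random move,
\begin{equation}\label{eq:few}
e(S_z,S_{z'})\le e(S,S_{z'})+o(n^2)\le e(S,S)+o(n^2)=o(n^2).
\end{equation}

\smallskip\noindent\emph{Averaging the copies.}
Put $f(p)=\Pr[p\in S_z]$.
Then $f\le\omega$ on $R_2$, and $\sum_pf(p)=(s+o(1))n$.
Averaging \eqref{eq:few} over independent $z$ and $z'$ shows that, for some positive $\theta=o(1)$,
$$\sum_{p}f(p)\sum_{q\in N_t(p)}f(q)\le\theta^3n^2.$$
Let $A_0$ be the set of the states $p\in R_2$ with $f(p)\ge\theta$ and $\sum_{q\in N_t(p)}f(q)\le\theta^2n$.
For each of these two conditions, the sum of $f$ over the states violating it is at most $\theta n$.
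So $\mu_\omega(A_0)\ge s>0$.
Moreover, $|N_t(p)\cap A_0|\le\theta n$ for every $p\in A_0$.
It remains to apply Lemma~\ref{lem:kemperman}.
\end{proof}

We can now give our counterpart of Theorem~\ref{thm:pf}. Let
$$\varphi(s)=\begin{cases}1/2-\min\{\kappa,2s\}&\text{for }0\le s\le\kappa,\\0&\text{for }\kappa<s\le1.\end{cases}$$
Since $\kappa\le1/2$, this function is non-negative and non-increasing.

\begin{lemma}\label{lem:compress}
Every subset $S\subseteq Q$ with $|S|\ge2$ satisfies $\lim d(S)/n^2\le\varphi(\mu(S))$.
\end{lemma}
\begin{proof}
Put $s=\mu(S)$ and $\tau=\lim d(S)/n^2$.
A shortest word compressing $S$ leads some pair through pairs on which $d$ takes all the values $d(S),d(S)-1,\ldots,1$.
In particular $\tau\le1/2$, which settles the case $s=0$.
So assume that $s>0$ and $\tau>0$.
By Corollary~\ref{cor:large} we have $s\le\kappa$, and thus $r_2>0$.

Take constants $0<t'<t<\tau$ with $t$ admissible for $R_1$ and $R_2$.
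The set $S\cdot u_2\subseteq R_2$ has measure $s$ and satisfies $d(S\cdot u_2)>tn^2$.
By Lemmas~\ref{lem:lift} and~\ref{lem:small}, the number $h=r_1(1-\rho_{R_1}(t))$ satisfies
$$h\ge2\kappa\min\{1,2s/\kappa\}=2\min\{\kappa,2s\}.$$

Let $p$ be any state of $Q$.
Write $p=q\cdot w$ with $q\in R_1$ and $w\in\Sigma^{\le n-1}$, and let $B=R_1\setminus N_t(q)$.
Since $wu_1$ is a move of $R_1$, we have $\mu(B\cdot w)\ge\mu(B\cdot wu_1)=\mu(B)=h$.
By \eqref{eq:drop}, the set $B\cdot w$ is disjoint from $N_{t'}(p)$.
So $\mu(N_{t'}(p))\le1-h$ for every $p\in Q$.

It follows that $d$ is at most $t'n^2$ on at most $(1-h+o(1))n^2/2$ unordered pairs of distinct states.
By the first paragraph, there are at least $\lfloor t'n^2\rfloor$ such pairs.
Hence $t'\le(1-h)/2\le\varphi(s)$, and $t'$ can be taken arbitrarily close to $\tau$.
\end{proof}

Summing over the sizes of subsets gives the main result.

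\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is $n_0$ such that every synchronizing automaton $\mathscr{A}$ with $n\ge n_0$ states satisfies
$$\rt(\mathscr{A})\le\left(\frac1{12}+\varepsilon\right)n^3.$$
\end{theorem}
\begin{proof}
Consider first strongly connected automata.
For $2\le j\le n$, let $c(j)$ be the maximum of $d(S)$ over the subsets with $j$ states.
This function is non-increasing.
Compressing the current image repeatedly gives a reset word of length at most $\sum_jc(j)$.

Suppose that $\sum_jc(j)>(1/12+\varepsilon/2)n^3$ for strongly connected synchronizing automata with arbitrarily large $n$, and take a sequence of them as our fixed sequence.
For a constant $k$, split the range of $j$ into the intervals $in/k<j\le(i+1)n/k$, where $0\le i<k$.
Lemma~\ref{lem:compress}, applied to the smallest $j\ge2$ in each interval, gives
$$\lim\frac1{n^3}\sum_{j=2}^nc(j)\le\frac1k\sum_{i=0}^{k-1}\varphi(i/k).$$
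As $k$ grows, the right side tends to
$$\int_0^1\varphi(s)\,ds=\frac\kappa2-\frac{3\kappa^2}4=\frac1{12}-\frac34\left(\kappa-\frac13\right)^2\le\frac1{12},$$
which is a contradiction.
Since always $c(j)\le\binom n2$, there is therefore a number $K=K(\varepsilon)$ such that $\sum_jc(j)\le(1/12+\varepsilon/2)n^3+K$ in every strongly connected synchronizing automaton.

Now let $\mathscr{A}$ be any synchronizing automaton, and let $Q_0$ be the set of the states reachable from every state.
It is non-empty and closed under all letters, and it forms a strongly connected synchronizing automaton.
Mapping the states into $Q_0$ one after another takes at most $n^2$ letters.
Hence $\rt(\mathscr{A})\le n^2+(1/12+\varepsilon/2)n^3+K$, which proves the theorem.
\end{proof}

The constructions in \cite{Shitov,Szykula} put avoiding words in front of the word built so far.
In our proof, avoiding words occur only in the analysis, and the reset word itself is obtained by greedy compression.

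\begin{proposition}
There is a polynomial algorithm that, given a synchronizing $n$-state automaton, finds a reset word of length at most $n^3/12+o(n^3)$.
\end{proposition}
\begin{proof}
We map all states into $Q_0$ along shortest paths, and then repeatedly append a shortest word compressing the current image.
Such a word is found by breadth-first search on pairs of states, as in \cite{Eppstein}.
The proof of Theorem~\ref{thm:main} bounds the length of the result.
\end{proof}

\section{Further remarks and open problems}

The new bound is still cubic.
We indicate three directions in which the method might be developed.

\medskip
\noindent\textbf{$\bullet$ Subsets of linear size}:
By Corollary~\ref{cor:large}, in a strongly connected synchronizing automaton every subset with at least $(1/2+\varepsilon)n$ states is compressed by a word of length $o(n^2)$.
The threshold $1/2$ comes from the exchange in Lemma~\ref{lem:sparse}, which needs $S^+$ to be smaller than $S$.
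A positive answer to the following question would give $\rt(\mathscr{A})=o(n^3)$.
\begin{openproblem}
Is it true that, for every fixed $s>0$, every subset with at least $sn$ states of a strongly connected synchronizing automaton is compressed by a word of length $o(n^2)$?
\end{openproblem}

\medskip
\noindent\textbf{$\bullet$ Merging a few states}:
The first part of Corollary~\ref{cor:triple} gives a subquadratic bound for \cite[Open Problem~4]{Szykula}.
The second part improves the bound of about $0.1545n^2$ on the triple rendezvous time \cite{GJ}.
Both quantities are conjectured to be linear \cite{SzykulaOpen}, and examples requiring about $4n/3$ letters are known \cite{WD,Zhang}.
Our argument stops at three states, because the word merging them may be too long to serve as $v$ in Theorem~\ref{thm:hall}.
\begin{openproblem}
Does Theorem~\ref{thm:hall} remain true for all words $v$ of length $o(n^2)$?
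\end{openproblem}

\medskip
\noindent\textbf{$\bullet$ The error term}:
Theorem~\ref{thm:main} does not specify $n_0$, so it does not replace the explicit bound of \cite{Szykula} for any given $n$.
A direct quantitative version of our proof would inherit the very large constants of the regularity lemma.
\begin{openproblem}
Prove that $\rt(\mathscr{A})\le n^3/12+O(n^{3-c})$ for some $c>0$.
\end{openproblem}

\end{document}
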